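\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Giant clusters in gelling coagulation processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Marcus--Lushnikov process on $n$ particles, clusters of sizes $x$ and $y$ merge at rate $K(x,y)/n$, and the cluster densities are described by Smoluchowski's coagulation equation. The kernel $K=xy$ gives the random graph process, whose giant component is born when the susceptibility (the second moment) blows up. For other kernels of degree $\lambda>1$ it is known that the second moment blows up, and that mass is eventually lost to an infinite cluster (``gelation''). The scaling theory of gelation assumes that these two events are simultaneous.

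We prove this for every continuous homogeneous kernel of degree $\lambda\in(1,2]$ which is positive on the diagonal and grows at most linearly in each variable. At the same time $t_c$, the largest cluster of the random process passes from size $O(\log n)$ to size $\Omega(n)$. We also show that the gel mass is H\"older continuous in time. Finally, for kernels close to $xy$ we construct self-similar gelling solutions. For $K=(xy)^{\lambda/2}$ and $\lambda\to2$ their exponent is $\frac52-\frac34(2-\lambda)+o(2-\lambda)$, which is smaller than the classical prediction $(\lambda+3)/2$.
\end{abstract}

\section{Introduction}
\subsection{The gelation problem and the coagulation process}

In the Erd\H{o}s--R\'enyi process on $n$ vertices, two components merge at a rate proportional to the product of their sizes. The expected size of the component of a random vertex diverges at a certain time, and a giant component appears immediately afterwards. Replacing the product by a general symmetric kernel $K$ gives the coagulation process of Marcus and Lushnikov (see the survey \cite{Aldous99}). Its deterministic counterpart is Smoluchowski's equation for the distribution $f_t$ of cluster sizes:
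\begin{equation}\label{smol}
\frac{d}{dt}\ip{\varphi}{f_t}=\frac12\iint K(x,y)\,D\varphi(x,y)\,f_t(dx)f_t(dy),
\end{equation}
where $D\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$.

When $K$ is homogeneous of degree $\lambda>1$, this equation has two natural critical times. One is the time at which the second moment of $f_t$ blows up. The other is the \emph{gelation time}, after which the first moment is no longer conserved. Norris \cite{Norris} showed that up to the first time the solution is unique, conserves mass and is the limit of the random process (see also \cite{FL06}). Finiteness of the second time was proved, in increasing generality, by Jeon \cite{Jeon}, by Escobedo, Mischler and Perthame \cite{EMP} and by Fournier \cite{Fournier}. Upper bounds on the time needed to form large clusters in the random process appear in \cite{Rez,AIM}.

These results leave room for an intermediate phase, in which the second moment is infinite but no gel has formed. The scaling theory of \cite{HEZ,vDE} takes it for granted that there is no such phase. To the best of our knowledge, this has been proved only for special kernels for which the equation of the second moment closes, such as bilinear ones \cite{HP} (see also \cite{Aldous98}). The analogous statement for Achlioptas processes was conjectured by Riordan and Warnke \cite{RW15}.

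A second basic problem concerns the form of the singularity. Scaling theory predicts a self-similar solution which develops a tail $x^{-\tau}$ with $\tau=(\lambda+3)/2$, whereas the computations of Lee \cite{Lee} indicate a smaller exponent. Self-similar solutions are known to exist for wide classes of kernels with $\lambda<1$ \cite{FL05,EMR}. For $\lambda>1$ the only rigorous results we know concern $K=xy$ \cite{MP} and the diagonal kernel with large $\lambda$ \cite{BNV}. Kernels near $xy$ were studied by formal expansions and numerically in \cite{BF}.

In this paper we settle the first problem, and solve the second for kernels near $xy$. Our starting point is the method of Amir, Gurel-Gurevich, Lubetzky and Singer \cite{AGLS}, which builds on \cite{SW}. They consider a graph process whose edge weights have a bounded ratio, and place it between two time changes of the Erd\H{o}s--R\'enyi process. The giant then appears exactly at the singularity of a Riccati equation for the susceptibility.

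In the coagulation process an edge has weight $K(x,y)/xy$. This is bounded above but not below, so only one half of that comparison survives. However, among clusters of size close to $R$ the weight is of order $R^{\lambda-2}$. We therefore compare with a time change of the multiplicative dynamics on each scale separately, and obtain one Riccati inequality for every $R$. If gelation is not imminent then all scales are slow, and an interpolation argument shows that the second moment cannot blow up.

\subsection{Notations and main results}

Throughout, $K:(0,\infty)^2\to[0,\infty)$ is continuous and symmetric, and there are constants $\lambda,q\in(1,2]$, $k_0>0$ and $K_0\ge1$ such that
\begin{equation}\label{K}
K(x,y)\le K_0x^{\lambda-1}y\quad(x\le y),\qquad K(x,y)\ge k_0x^\lambda\quad(x\le y\le qx).
\end{equation}
This holds whenever $K$ is homogeneous of degree $\lambda\in(1,2]$, $K(1,1)>0$ and $K(1,y)=O(y)$ as $y\to\infty$. The standard examples are
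\begin{equation}\label{ab}
K(x,y)=\tfrac12(x^\alpha y^\beta+x^\beta y^\alpha),\qquad \alpha,\beta\le1,\quad\lambda=\alpha+\beta>1.
\end{equation}
Note that \eqref{K} implies $K\le K_0(1+x)(1+y)$. Write $M_p(t)=\ip{x^p}{f_t}$.

\begin{definition}
A \emph{solution} on $[0,T)$ is a measurable family $(f_t)$ of measures on $(0,\infty)$, with $M_0+M_1$ locally bounded, which satisfies the integrated form of \eqref{smol} for every bounded measurable $\varphi$.
\end{definition}

The test functions $1$ and $\min\{x,N\}$ show that $M_0$ and $M_1$ are nonincreasing. We denote the mass distribution, the gel mass and the mass above size $R$ by
$$m_t(dx)=xf_t(dx),\qquad g(t)=M_1(0)-M_1(t),\qquad U(t,R)=m_t([R,\infty)),$$
and we set
$$\Lambda(t)=\sup_{R>0}R^{\lambda-1}U(t,R).$$
Our main result identifies the two critical times.

\begin{theorem}\label{main}
Let $f_0\neq0$ satisfy $M_0(0)+M_p(0)<\infty$ for some $p\ge2$ with $p>\lambda$. There is a time $t_c\in(0,\infty)$ with the following properties.
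\begin{enumerate}
\item There is exactly one solution on $[0,t_c)$. It conserves mass, $M_p$ is locally bounded on $[0,t_c)$, and
$$M_\lambda(t)\ge\frac{c}{t_c-t},\qquad \Lambda(t)\le\frac{C}{t_c-t},$$
where $c,C>0$ depend only on the constants in \eqref{K}. In particular, $M_2(t)\to\infty$ as $t\uparrow t_c$.
\item Every solution defined on a longer interval satisfies $M_1(t)<M_1(0)$ for all $t>t_c$.
\end{enumerate}
\end{theorem}

Solutions on $[0,\infty)$ are known to exist, for instance, for the kernels \eqref{ab} with $\alpha,\beta<1$ (see \cite{BLL}).

We view the random process as a graph process $\G(t)$ on $n$ vertices. It starts with no edges, and each pair of vertices lying in distinct components, of sizes $x$ and $y$, becomes an edge at rate $K(x,y)/(nxy)$. Let $L(t)$ be the size of the largest component, and let $S(G)=\frac1n\sum_C|C|^2$ be the susceptibility of a graph $G$ with components $C$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

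\begin{theorem}\label{random}
Let $t_c$ and $M_2$ correspond to $f_0=\delta_1$.
\begin{enumerate}
\item Subcritical phase: if $t<t_c$, then $S(\G(t))\to M_2(t)$ in probability, and $L(t)=O(\log n)$ with high probability.
\item Supercritical phase: if $t>t_c$, there is $\delta>0$ such that $L(t)\ge\delta n$ with high probability.
\end{enumerate}
\end{theorem}

The next theorem shows that the gel mass cannot jump, at $t_c$ or later.

\begin{theorem}\label{holder}
There is $\kappa>0$, depending only on the constants in \eqref{K}, such that every solution on $[0,T)$ satisfies
$$g(t+\epsilon)-g(t-\epsilon)\le2M_1(0)\,(\epsilon/\epsilon_0)^\kappa$$
whenever $0<\epsilon\le\epsilon_0<\min\{t,T-t\}$.
\end{theorem}

Our last result concerns self-similar solutions. These have infinite mass near size $0$, so for them \eqref{smol} is understood with $\varphi\in C_c^2((0,\infty))$.

\begin{theorem}\label{selfsim}
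There is $\delta>0$ such that the following holds. Let $K$ be homogeneous of degree $\lambda\in[2-\delta,2]$, with
\begin{equation}\label{near}
(1-\delta)\,xy^{\lambda-1}\le K(x,y)\le(1+\delta)\,x^{\lambda-1}y\qquad(x\le y).
\end{equation}
Then there are $\tau\in(2,1+\lambda)$ and a function $\Phi\ge0$ such that
$$f_t(dx)=s^{-\tau}\Phi(x/s)\,dx,\qquad s=(-t)^{-1/(1+\lambda-\tau)},$$
solves \eqref{smol} for $t<0$. All moments of $\Phi$ of order greater than $\tau-1$ are finite, and $R^{\tau-2}\int_R^\infty x\Phi(x)\,dx$ has a finite positive limit as $R\to0$.

For the kernels \eqref{ab}, which satisfy \eqref{near}, the solutions constructed have
$$\tau=\tfrac52-\tfrac34(2-\lambda)+o(2-\lambda)\qquad\text{as }\lambda\uparrow2.$$
\end{theorem}

Thus at time $0$ the mass above size $R$ is a positive constant times $R^{2-\tau}$. For the kernels \eqref{ab} with $\lambda<2$ close to $2$ we get $\tau<(\lambda+3)/2$, in agreement with \cite{Lee}.

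Section \ref{sec:dom} contains the two comparisons with the multiplicative dynamics. Theorem \ref{main} is proved in Section \ref{sec:eq}, Theorem \ref{random} in Section \ref{sec:random}, and Theorem \ref{holder} in Section \ref{sec:gel}. In Section \ref{sec:self} we construct the self-similar solutions and compute the asymptotics of $\tau$. Section \ref{sec:end} lists some remaining questions.

\section{Comparisons with the multiplicative dynamics}\label{sec:dom}
\subsection{The relation between $\G$ and the random graph process}

We use two results from the literature. The first is Theorem 2.1 and the hydrodynamic limit in Section 4 of \cite{Norris}, applied with the bound $K\le K_0(1+x)(1+y)$. Norris uses compactly supported test functions. This makes no difference here, by dominated convergence, since $\iint Kf_tf_t$ is locally bounded.

\begin{theorem}[\cite{Norris}]\label{norris}
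Suppose $M_0(0)+M_2(0)<\infty$. Among the solutions for which $M_2$ is locally integrable there is a unique maximal one. It is defined on an interval $[0,\zeta)$ with $\zeta\ge[K_0\ip{(1+x)^2}{f_0}]^{-1}$, and it conserves mass. Any solution starting from $f_0$ agrees with it where both are defined.

If $f_0=\delta_1$, $t<\zeta$ and $k\in\mathbb N$, then the number of components of size $k$ in $\G(t)$, divided by $n$, tends to $f_t(\{k\})$ in probability.
\end{theorem}

A graph has a \emph{$(k,c)$ component tail} if, for every $s$, at most $ke^{-cs}n$ of its vertices lie in components of size at least $s$. All its components then have size $O(\log n)$.

\begin{theorem}[{\cite[Theorem 3.1]{SW}}]\label{sw}
Let $k,c,\ell,\hat t>0$ with $\hat t\ell<1$. There are $k^+,c^+>0$ such that, if $G$ has a $(k,c)$ component tail and $S(G)\le\ell$, then the union of $G$ with an independent copy of $G(n,\hat t/n)$ has a $(k^+,c^+)$ component tail with high probability.
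\end{theorem}

The following is the half of the comparison in \cite{AGLS} that remains valid.

\begin{claim}\label{upper}
Given $\G(t)$, the graph $\G(t+\Delta)$ can be coupled to lie in the union of $\G(t)$ and an independent copy of $G(n,K_0\Delta/n)$.
\end{claim}
\begin{proof}
For $x,y\ge1$ we have $K(x,y)\le K_0xy$. Offer each pair of vertices at rate $K_0/n$, and accept a pair joining distinct components of sizes $x,y$ with probability $K(x,y)/(K_0xy)$.
\end{proof}

\subsection{A Riccati inequality at every scale}

We now replace the missing half. The use of a concave power as a test function goes back to \cite{EMP}, and the restriction to clusters of comparable size appears in \cite{Fournier,AIM}. Fix $R>0$ and put
$$\eta=\frac{\lambda-1}2,\qquad\psi_R(x)=x\min\{1,(R/x)^\eta\},\qquad I_j=[Rq^j,Rq^{j+1})\quad(j\ge0).$$
Since $\psi_R$ is concave and vanishes at $0$, the function $-D\psi_R$ is nonnegative and nondecreasing in each variable. For $x,y\in I_j$ we therefore have $-D\psi_R\ge(2-2^{1-\eta})R^\eta(Rq^j)^{1-\eta}$, and \eqref{K} gives
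\begin{equation}\label{band}
-K(x,y)D\psi_R(x,y)\ge c_0R^{\lambda-1}q^{j\eta}\,xy,\qquad c_0=k_0(2-2^{1-\eta})q^{-2}.
\end{equation}
So within each band the clusters merge at least as fast as in a time change of the multiplicative dynamics. The bands are combined by the Cauchy--Schwarz inequality: with $c_1=\frac12c_0(1-q^{-\eta})$, any numbers $u_j\ge0$ satisfy
\begin{equation}\label{cs}
\tfrac12c_0\sum_jq^{j\eta}u_j^2\ge c_1\Big(\sum_ju_j\Big)^2.
\end{equation}

We also need an elementary fact. If $u$ is bounded on $[s,t]$ and $u_0,c>0$, then
\begin{equation}\label{riccati}
u(r)\ge u_0+c\int_s^ru^2\ \text{ for all }r\in[s,t]\quad\Longrightarrow\quad cu_0(t-s)\le1.
\end{equation}
Indeed, $w(r)=u_0+c\int_s^ru^2$ satisfies $(1/w)'\le-c$.

Define $H_R(t)=M_1(0)-\ip{\psi_R}{f_t}$. Then $H_R-g=\ip{x-\psi_R}{f_t}$, so with $c_2=1-2^{-\eta}$,
\begin{equation}\label{HU}
c_2U(t,2R)\le H_R(t)-g(t)\le U(t,R).
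\end{equation}

\begin{proposition}\label{sprinkle}
There is $C_1\ge1$, depending only on the constants in \eqref{K}, such that every solution satisfies, for all $s<t$ and $R>0$,
$$U(s,R)\le C_1\Big(g(t)-g(s)+\frac{R^{1-\lambda}}{t-s}\Big).$$
\end{proposition}
\begin{proof}
Apply \eqref{smol} to the concave function $\min\{\psi_R,N\}$ and let $N\to\infty$. By Fatou's lemma, \eqref{band} and \eqref{cs},
$$H_R(r)\ge H_R(s)+c_1R^{\lambda-1}\int_s^rU(r',R)^2\,dr'\qquad(s\le r\le t).$$
Let $u(r)=H_R(r)-g(t)$. By \eqref{HU} and the monotonicity of $g$, we have $u(r)\le U(r,R)$ on $[s,t]$. If $u(s)>0$ then $u$ stays positive, and \eqref{riccati} applies with $u_0=u(s)$. In either case $u(s)\le R^{1-\lambda}/(c_1(t-s))$. Hence, by \eqref{HU},
$$c_2U(s,2R)\le g(t)-g(s)+\frac{R^{1-\lambda}}{c_1(t-s)}.$$
Replacing $2R$ by $R$ completes the proof.
\end{proof}

In particular,
\begin{equation}\label{typeI}
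g(t)=0\quad\Longrightarrow\quad\Lambda(s)\le\frac{C_1}{t-s}\quad\text{for all }s<t.
\end{equation}

\section{The susceptibility of the coagulation equation}\label{sec:eq}
\subsection{Propagation of moments}

The growth rate of a high moment is controlled by $M_\lambda$. A bound on $\Lambda$ falls short of a bound on $M_\lambda$, but only by a logarithm of the high moment itself. As in the criterion of Beale, Kato and Majda \cite{BKM}, this loss is affordable.

For $p>1$ and $N\ge1$, let $\varphi_N$ be the convex function with $\varphi_N(0)=0$ and $\varphi_N'(x)=p\min\{x,N\}^{p-1}$. Then
$$x\min\{x,N\}^{p-1}\le\varphi_N(x)\le x^p,$$
and $\varphi_N\uparrow x^p$ as $N\to\infty$. Put
$$S_N(t)=\ip{\varphi_N}{f_t},\qquad Q_N(t)=\ip{\min\{x,N\}^{\lambda-1}}{m_t}.$$

\begin{lemma}\label{moments}
Suppose that a solution conserves mass on $[0,t_1)$.
\begin{enumerate}
\item For almost every $t<t_1$ we have $S_N'\le C_pQ_NS_N$, where $C_p=p2^{p-1}K_0$.
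\item If $p>\lambda$, $M_p(0)<\infty$, $t_1<\infty$ and $\Lambda$ is bounded on $[0,t_1)$, then $M_p$ is bounded on $[0,t_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\varphi_N-pN^{p-1}x$ is bounded and mass is conserved, so \eqref{smol} holds for $\varphi_N$. Let $x\le y$. In
$$D\varphi_N(x,y)=\int_0^x\big(\varphi_N'(u+y)-\varphi_N'(u)\big)\,du$$
the integrand vanishes for $u\ge N$, and it is at most $\varphi_N'(2y)\le p2^{p-1}\varphi_N(y)/y$. Since $\lambda\le2$, we have $x^{\lambda-1}\min\{x,N\}\le x\min\{x,N\}^{\lambda-1}$. Together with \eqref{K} this gives
$$K(x,y)D\varphi_N(x,y)\le C_p\,x\min\{x,N\}^{\lambda-1}\varphi_N(y),$$
and part 1 follows by integrating over $x\le y$.

For part 2, write $Q_N=(\lambda-1)\int_0^NR^{\lambda-2}U(t,R)\,dR$. For $R\le N$ we have
$$U(t,R)\le\min\{M_1(0),\ \Lambda R^{1-\lambda},\ S_NR^{1-p}\}.$$
Let $R_*=(e+S_N)^{1/(p-\lambda)}$, and use these three bounds for $R\le1$, $1<R\le R_*$ and $R>R_*$ respectively. We obtain
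$$Q_N\le M_1(0)+\frac{1+\Lambda\log(e+S_N)}{p-\lambda}.$$
By part 1, $y=\log(e+S_N)$ satisfies $y'\le C(1+y)$ with $C$ independent of $N$. Also $y(0)\le\log(e+M_p(0))$. Now apply Gronwall's inequality and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $t_c=\zeta$ be as in Theorem \ref{norris}. On $[0,t_c)$ the solution is unique and conserves mass. Since $\Lambda(0)>0$, \eqref{typeI} shows that $t_c<\infty$ and $\Lambda(t)\le C_1/(t_c-t)$. By Lemma \ref{moments}, $M_p$ is locally bounded on $[0,t_c)$, and hence so is $M_2\le M_1+M_p$.

Next, $M_2$ is unbounded on $[0,t_c)$. Otherwise Theorem \ref{norris}, applied at a time close to $t_c$, would extend the maximal solution. Using Lemma \ref{moments} once more, we deduce that
\begin{equation}\label{unbounded}
\sup_{t<t_c}\Lambda(t)=\infty.
\end{equation}

For the lower bound on $M_\lambda$, apply part 1 of Lemma \ref{moments} with exponent $\lambda$. Then $Q_N\le S_N$, so $S_N'\le C_\lambda S_N^2$. If $C_\lambda M_\lambda(t)(t_c-t)<1$ for some $t$, it follows that $M_\lambda$ is bounded on $[t,t_c)$. As $Q_N\le M_\lambda$, the same inequality with exponent $2$ then shows that $M_2$ is bounded on $[t,t_c)$, a contradiction. This proves part 1, because $M_\lambda\le M_1+M_2$.

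Finally, suppose that some solution has $g(t)=0$ at a time $t>t_c$. By \eqref{typeI}, $\Lambda\le C_1/(t-t_c)$ on $[0,t_c)$. This contradicts \eqref{unbounded} and proves part 2. \qed

\section{The phase transition of the random process}\label{sec:random}
\subsection{The subcritical phase}

We follow the induction over short time intervals used in \cite{SW,AGLS}.

\begin{proof}[Proof of Theorem \ref{random}, part 1]
Fix $t<t_c$. By Theorem \ref{main}, $\ell=1+\sup_{[0,t]}M_2$ is finite. Divide $[0,t]$ into equal intervals of length $\Delta$, where $K_0\Delta\ell<1$. We claim that for each $j\le t/\Delta$ there are $k_j,c_j>0$ such that $\G(j\Delta)$ has a $(k_j,c_j)$ component tail with high probability. This is clear for $j=0$.

Assume it for some $j$. The tail bound and the convergence in Theorem \ref{norris} imply that $S(\G(j\Delta))\to M_2(j\Delta)$ in probability. Thus $S(\G(j\Delta))\le\ell$ with high probability, and Claim \ref{upper} and Theorem \ref{sw} give the claim for $j+1$. Both assertions now follow by taking $j=t/\Delta$.
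\end{proof}

\subsection{The supercritical phase}

\begin{proof}[Proof of Theorem \ref{random}, part 2]
Let $\epsilon=t-t_c$. By \eqref{unbounded} and \eqref{HU}, there are $s<t_c$ and $R>0$ such that $h=H_R(s)$ satisfies
\begin{equation}\label{choice}
c_1R^{\lambda-1}h\epsilon>2.
\end{equation}
Let $H(r)=1-\frac1n\sum_C\psi_R(|C|)$, where the sum is over the components of $\G(r)$. Since $\psi_R(x)/x\to0$ as $x\to\infty$, Theorem \ref{norris} gives $H(s)\to h$ in probability.

The process $H$ is nondecreasing, takes values in $[0,1]$, and has jumps at most $(R/n)^\eta$. Its drift is
$$d(r)=-\frac1{2n^2}\sum_{C\ne C'}K(|C|,|C'|)\,D\psi_R(|C|,|C'|).$$
The martingale $H(r)-H(s)-\int_s^rd$ has expected quadratic variation at most $(R/n)^\eta$. By Doob's inequality, with high probability
\begin{equation}\label{mart}
H(r)\ge\tfrac34h+\int_s^rd\qquad\text{for all }r\in[s,t].
\end{equation}

To bound the drift, discard one largest component from each nonempty band $I_j$, and let $nu_j$ be the number of vertices left in that band. The sum of $|C||C'|$ over ordered pairs of distinct components in the band is at least $(nu_j)^2$. At most $C_2L(r)$ vertices were discarded in total, where $C_2=q^2/(q-1)$. Moreover, $H(r)$ is at most the fraction of vertices in components of size at least $R$. By \eqref{band} and \eqref{cs},
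$$d(r)\ge c_1R^{\lambda-1}\big(H(r)-C_2L(r)/n\big)_+^2.$$

Put $\delta=h/(4C_2)$. If \eqref{mart} holds and $L(t)<\delta n$, then $u=H-h/4$ satisfies the hypothesis of \eqref{riccati} with $u_0=h/2$ and $c=c_1R^{\lambda-1}$. Since $t-s>\epsilon$, this contradicts \eqref{choice}.
\end{proof}

\section{The behavior of the gel mass}\label{sec:gel}

The idea of this section comes from the proof of Riordan and Warnke \cite{RW12} that Achlioptas processes are continuous: mass which crosses a scale must leave a part of itself behind. To obtain a power law, we run this argument on time intervals whose length is adapted to the amount of mass present, as in DiBenedetto's intrinsic scaling \cite{DiB}.

If $xh(x)$ is bounded, then \eqref{smol} with $\varphi=xh$ reads
\begin{equation}\label{massform}
\frac d{dt}\ip{h}{m_t}=\iint\frac{K(x,y)}y\big(h(x+y)-h(x)\big)\,m_t(dx)m_t(dy).
\end{equation}
Let $Z(t,R)=g(t)+U(t,R)=M_1(0)-m_t((0,R))$. This is nonincreasing in $R$, and by \eqref{massform} it is nondecreasing in $t$. Choose constants in the following order:
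\begin{gather*}
\sigma=\frac1{288K_0},\qquad B\ge2\ \text{ with }\ \frac{2C_1B^{1-\lambda}}\sigma\le\frac18,\\
A\ge3B\ \text{ with }\ A^{\lambda-1}\ge\frac4\sigma,\qquad\theta=1-\min\Big\{\frac1{8C_1},\frac{e^{-B}}{72}\Big\}.
\end{gather*}

\begin{lemma}\label{osc}
Consider a solution on a time interval containing $[-1,1]$. Suppose that $Z(1,1)-g(-1)\le1$, and that $U(t,A^{-i})\le2^i$ for all integers $i\ge0$ and all $|t|\le1$. Then $Z(\sigma/2,A)-g(-\sigma/2)\le\theta$.
\end{lemma}
\begin{proof}
Write $g_0=g(-1)$. For $|t|\le1$ the hypotheses give $U(t,1)\le1$, $U(t,1/2)\le2$ and
\begin{equation}\label{small}
\int_{(0,1)}y^{\lambda-1}m_t(dy)\le\sum_{i\ge1}2^iA^{-(i-1)(\lambda-1)}\le4.
\end{equation}
The quantity $Z(-\sigma,1)-g_0$ is the sum of $g(-\sigma)-g_0$, $U(-\sigma,B)$ and $m_{-\sigma}([1,B))$. Hence one of the following three cases occurs.

\emph{Case 1: $Z(-\sigma,1)-g_0\le1/2$.} Let $h(x)=\min\{1,(2-x)_+\}$ and $W(t)=M_1(0)-\ip h{m_t}$, so that $Z(t,2)\le W(t)\le Z(t,1)$. The difference $h(x)-h(x+y)$ is at most $\min\{y,1\}$, and it vanishes unless $x<2$ and $\max\{x,y\}>1/2$. By \eqref{K}, its product with $K/y$ is at most $2K_0y^{\lambda-1}$ if $y\le x$, and at most $K_0x^{\lambda-1}$ if $y>x$. Therefore
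$$W'(t)\le3K_0\,U(t,1/2)\int_{(0,2)}y^{\lambda-1}m_t(dy)\le36K_0.$$
It follows that $Z(\sigma,2)\le Z(-\sigma,1)+72K_0\sigma\le g_0+3/4$.

\emph{Case 2: $g(-\sigma)-g_0\ge1/8$ or $U(-\sigma,B)\ge1/4$.} Here $g(-\sigma/2)\ge g_0+1/(8C_1)$. This is immediate in the first alternative. In the second it follows from Proposition \ref{sprinkle} and the choice of $B$.

\emph{Case 3: $m_{-\sigma}([1,B))\ge1/8$.} For $|t|\le\sigma$ let
$$b(t)=2Be^{4K_0(t+\sigma)}\le3B,\qquad h_t(x)=\mathbf 1_{x\ge1}\,(b(t)-x)_+^2,\qquad V(t)=\ip{h_t}{m_t}.$$
The map $t\mapsto f_t$ is locally Lipschitz in total variation. So $V'$ equals $\ip{\partial_th_t}{m_t}$ plus the right side of \eqref{massform}, for almost every $t$. Points $x<1$ and $x\ge b$ contribute nonnegatively, so fix $x\in[1,b)$.

For $y<1$ we have $h_t(x+y)-h_t(x)\ge-2y(b-x)$ and $K\le K_0y^{\lambda-1}b$. By \eqref{small}, these $y$ contribute at least $-8K_0b(b-x)=-\partial_th_t(x)$. For $y\ge1$ we have $K/y\le K_0x\le3K_0B$, so these $y$ contribute at least $-3K_0Bh_t(x)$. Thus $V'\ge-3K_0BV$.

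Since $V(-\sigma)\ge B^2/8$ and $V(\sigma)\le9B^2m_\sigma([1,3B))$, we get $m_\sigma([1,3B))\ge e^{-B}/72$. Hence $Z(\sigma,3B)\le g_0+1-e^{-B}/72$.

In each case the conclusion follows from the monotonicity of $Z$ and $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
We may assume that $M_1(0)>0$. Define $\omega_j=M_1(0)\theta^j$, $R_j=R_0A^j$ and $\epsilon_j=R_j^{1-\lambda}/\omega_j$, with $R_0$ chosen so that $\epsilon_0$ has the given value. As $\theta\ge1/2$, we have $\epsilon_{j+1}/\epsilon_j=A^{1-\lambda}/\theta\le\sigma/2$. We claim that
\begin{equation}\label{induct}
Z(t+\epsilon_j,R_j)-g(t-\epsilon_j)\le\omega_j\qquad\text{for all }j\ge0.
\end{equation}
This is trivial for $j=0$. Assume it for $0,\dots,j$. Move the origin of time to $t$, and measure size, mass and time in units of $R_j$, $\omega_j$ and $\epsilon_j$. By \eqref{massform}, the result is a solution for the kernel $R_j^{-\lambda}K(R_jx,R_jy)$, which satisfies \eqref{K} with the same constants.

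The hypotheses of Lemma \ref{osc} hold. The bound on $U(\cdot,A^{-i})$ follows from \eqref{induct} for $j-i$ when $i\le j$. When $i>j$ it holds because the total mass is at most $\theta^{-j}$. The lemma now gives \eqref{induct} for $j+1$.

In particular $g(t+\epsilon_j)-g(t-\epsilon_j)\le\omega_j$, and the theorem follows with $\kappa=\log(1/\theta)/\log(\theta A^{\lambda-1})$.
\end{proof}

\section{Self-similar blow-up}\label{sec:self}

In this section we prove Theorem \ref{selfsim}. As in \cite{FL05,EMR}, the profile is a stationary point of a rescaled evolution. The difference is that no conservation law dictates the rescaling. Instead we normalize the susceptibility and the third moment, and read off the exponent afterwards.

\subsection{Construction of the profile}

We work with $\mu=x^2f$ and write $\nu_p=\ip{x^p}\mu$. Put $\epsilon=1/20$, and let $\mathcal P$ be the set of probability measures on $(0,\infty)$ with
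$$\nu_1=1,\qquad\nu_2\le4,\qquad\nu_{-\epsilon}\le20.$$
This set is nonempty, convex and weakly compact. The function $W(x)=x+x^{-3\epsilon/4}$ is uniformly integrable over $\mathcal P$.

Let $\rho=K/(xy)$. In terms of $\mu$, the right side of \eqref{smol} for $\varphi=x^2u$ is
$$\mathcal C(\mu,u)=\iint\rho\,\Gamma u\;d\mu\,d\mu,\qquad\Gamma u=\frac{D(x^2u)}{2xy}.$$
We have
\begin{gather*}
\Gamma1=1,\qquad\Gamma x=\tfrac32(x+y),\qquad\Gamma x^2=2x^2+3xy+2y^2,\\
0\le\Gamma x^{-\epsilon}\le\max\{x,y\}^{-\epsilon}.
\end{gather*}
The last bound holds because $D(x^{2-\epsilon})=(2-\epsilon)\int_0^x\big((v+y)^{1-\epsilon}-v^{1-\epsilon}\big)dv\le2xy^{1-\epsilon}$, and symmetrically.

Let $\chi_N:(0,\infty)\to[0,1]$ be continuous, compactly supported and equal to $1$ on $[1/N,N]$. Define $\mathcal C_N$ like $\mathcal C$, with $\rho_N=\rho\,\chi_N(x)\chi_N(y)$ in place of $\rho$, and put $e_p=\mathcal C_N(\mu,x^p)$.

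\begin{lemma}\label{coeff}
Let $\xi=10^{-3}$. If $\delta\le\epsilon/2$ is small enough and $N$ is large enough, then every $\mu\in\mathcal P$ satisfies
$$|e_0-1|\le\xi,\quad|e_1-3|\le\xi,\quad e_2\le4\nu_2+3+\xi,\quad e_{-\epsilon}\le0.8\,\nu_{-\epsilon}+1.2+\xi.$$
\end{lemma}
\begin{proof}
If $\rho_N$ is replaced by $1$, these bounds hold with $\xi=0$. For the last one, the Paley--Zygmund inequality gives $\mu([0.1,\infty))\ge0.81/4>0.2$. So, splitting according to whether $y<0.1$,
$$\iint\max\{x,y\}^{-\epsilon}d\mu\,d\mu\le0.8\,\nu_{-\epsilon}+10^\epsilon,\qquad 10^\epsilon<1.2.$$

By \eqref{near}, $\rho_N\to1$ locally uniformly as $\delta\to0$ and $N\to\infty$, uniformly in $K$. Also $\rho_N\le\rho\le\gamma(\min\{x,y\})$, where $\gamma(x)=(1+\delta)\max\{1,x^{-\delta}\}$. For $x\le y$ we have $x^{-\epsilon/2}y^{-\epsilon}\le(xy)^{-3\epsilon/4}$. It follows that, with an absolute constant $C$,
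\begin{equation}\label{ui}
(1+\rho)\,\Gamma x^p\le CW(x)W(y)\qquad\text{for }p\in\{0,1,-\epsilon\}.
\end{equation}
Uniform integrability now gives the bounds on $e_0$, $e_1$ and $e_{-\epsilon}$. For $e_2$, note that
$$(\rho_N-1)\Gamma x^2\le7\big((\gamma(x)-1)y^2+(\gamma(y)-1)x^2\big),$$
and that $\ip{\gamma-1}\mu\to0$ uniformly on $\mathcal P$ as $\delta\to0$.
\end{proof}

For a time step $\theta>0$ define $\mu'$ by $\ip u{\mu'}=\ip u\mu+\theta\,\mathcal C_N(\mu,u)$. The negative part of the second term has density at most $\theta\int\rho_N(x,y)(x/y)\mu(dy)$ with respect to $\mu$. So $\mu'$ is a positive measure when $\theta$ is small in terms of $N$. Normalize it by setting
$$\ip u{F\mu}=\frac1{1+\theta e_0}\int u(bx)\,\mu'(dx),\qquad b=\frac{1+\theta e_0}{1+\theta e_1}.$$
The map $F$ is weakly continuous, and $\nu_0(F\mu)=\nu_1(F\mu)=1$. For $p\in\{2,-\epsilon\}$ we have, uniformly on $\mathcal P$,
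\begin{align*}
\nu_p(F\mu)&=(\nu_p+\theta e_p)(1+\theta e_0)^{p-1}(1+\theta e_1)^{-p}\\
&=\nu_p+\theta\big[e_p-(pe_1-(p-1)e_0)\nu_p\big]+O(\theta^2).
\end{align*}
By Lemma \ref{coeff}, the bracket is at most $3.1-\nu_2$ for $p=2$, and at most $1.3-0.1\nu_{-\epsilon}$ for $p=-\epsilon$. Hence $F(\mathcal P)\subset\mathcal P$ for small $\theta$.

By the Schauder--Tychonoff theorem, $F$ has a fixed point $\mu_N$. It satisfies
$$(1+\theta e_0)\ip{u(\cdot/b)}{\mu_N}-\ip u{\mu_N}=\theta\,\mathcal C_N(\mu_N,u).$$
Divide by $\theta$, and let $N\to\infty$ and $\theta\to0$ along a sequence for which $\mu_N\to\mu\in\mathcal P$. If $u\in C_c^2((0,\infty))$ then $\Gamma u$ is bounded and continuous. So \eqref{ui} allows us to pass to the limit, and
\begin{equation}\label{stat}
\mathcal C(\mu,u)=A\ip u\mu+B\ip{xu'}\mu,\qquad A=\mathcal C(\mu,1),\quad A+B=\mathcal C(\mu,x).
\end{equation}
Here $|A-1|\le\xi$ and $|B-2|\le2\xi$.

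Set $a=1-A/B\in(0.49,0.51)$ and $m=\mu/(Bx)$. With $h=xu$, equation \eqref{stat} becomes
\begin{equation}\label{profile}
\ip{xh'}m=a\ip hm+\iint\frac{K(x,y)}y\big(h(x+y)-h(x)\big)\,m(dx)m(dy).
\end{equation}
Let $w=1/(\lambda-1-a)$ and $s=(-t)^{-w}$, so that $s'/s=ws^{\lambda-1-a}$. By \eqref{profile} and homogeneity, the measures $m_t$ defined by
$$\ip h{m_t}=ws^{-a}\int h(sx)\,m(dx)$$
satisfy \eqref{massform} for $h\in C_c^2((0,\infty))$. We show next that $m$ has a density. This gives the required solution, with $\tau=2+a$ and $\Phi(x)=w\,m(x)/x$.

\subsection{The behavior of the profile at zero and at infinity}

Define
\begin{gather*}
U(R)=m([R,\infty)),\qquad\mathcal M(p)=\ip{x^p}m,\\
J(R)=\iint\frac{K(x,y)}y\mathbf 1_{x<R<x+y}\,m(dx)m(dy).
\end{gather*}
We know that $\mathcal M(p)<\infty$ for $1-\epsilon\le p\le3$, and that $\int J=\iint K\,dm\,dm<\infty$.

Equation \eqref{profile} says that $R\,m(dR)-(aU+J)\,dR$ has distributional derivative zero. It is a finite signed measure on $(0,\infty)$, so it vanishes. Thus $m$ has a density, and $Rm(R)=aU(R)+J(R)$. By Tonelli's theorem, \eqref{profile} holds for every nondecreasing, locally absolutely continuous $h$ with $h(0+)=0$. Moreover $(R^aU)'=-R^{a-1}J$, and so
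\begin{equation}\label{UJ}
R^aU(R)=\int_R^\infty y^{a-1}J(y)\,dy,\qquad\mathcal M(p)=\frac p{p-a}\int_0^\infty y^{p-1}J(y)\,dy\quad(p>a).
\end{equation}

\emph{Small sizes.} Let $a\le p\le1$. Use $(x+y)^p-x^p\le x^{p-1}y$ when $y\le x$, and $(x+y)^p-x^p\le y^p$ when $y>x$. Then \eqref{near} gives
\begin{align*}
p\int y^{p-1}J&=\iint\frac Ky\big((x+y)^p-x^p\big)\,dm\,dm\le4\iint_{x\le y}x^{\lambda-1}y^p\,dm\,dm\\
&\le4\,\mathcal M(\lambda-1-\epsilon/2)\,\mathcal M(p+\epsilon/2).
\end{align*}
The first moment on the right is finite, as $\lambda-1-\epsilon/2\ge1-\epsilon$. Decreasing $p$ in steps of at most $\epsilon/2$ and using \eqref{UJ}, we find that $\mathcal M(p)<\infty$ for all $p\in(a,3]$, and then that $\int y^{a-1}J<\infty$. This integral is the limit of $R^aU(R)$ as $R\to0$. It is positive because $m\neq0$.

\emph{Large sizes.} By Jensen's inequality, $\mathcal M(\lambda-1)\le20^{\delta/\epsilon}/B$. Decreasing $\delta$, we may assume that $(1+\delta)\mathcal M(\lambda-1)\le0.52$.

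Suppose that $p\ge13/4$ and $\mathcal M(p-1/4)<\infty$. Take $h(x)=x^{p-1/4}\min\{x,N\}^{1/4}$ in \eqref{profile}. Then $\ip hm<\infty$, $xh'\ge(p-1/4)h$, and $h(x)/x^p$ is nonincreasing. With a constant $C$ depending only on $p$, it follows that
$$\frac Ky\big(h(x+y)-h(x)\big)\le\begin{cases}(1+\delta)\,p\,y^{\lambda-1}h(x)+Cy^\lambda x^{p-1}&(y\le x),\\ (1+\delta)\,x^{\lambda-1}h(y)+Cx^\lambda y^{p-1}&(y>x).\end{cases}$$
Hence
$$\big(p-\tfrac14-a-0.52(p+1)\big)\ip hm\le2C\,\mathcal M(\lambda)\,\mathcal M(p-1).$$
The coefficient on the left is positive, so letting $N\to\infty$ gives $\mathcal M(p)<\infty$. By induction, $\mathcal M(p)<\infty$ for all $p>a$. This proves the first part of Theorem \ref{selfsim}.

\subsection{Asymptotic behavior of $\tau$ as $\lambda\to2$}

Consider the kernels \eqref{ab} with $\lambda\uparrow2$. We first identify the limit of $\mu$. Any subsequential limit $\mu_*\in\mathcal P$ satisfies \eqref{stat} with $\rho=1$, $A=1$ and $B=2$, by \eqref{ui}. Let
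$$\Psi(z)=\int\frac{1-e^{-zx}}x\,\mu_*(dx).$$
Taking $h=1-e^{-zx}$ in \eqref{profile} gives $2z\Psi'-\Psi=\Psi\Psi'$. Equivalently, $(z-\Psi)/\Psi^2$ is constant. Since $\nu_0=\nu_1=1$, letting $z\to0$ shows that the constant is $1/2$.

Thus the Laplace transform of $\mu_*$ is $\Psi'(z)=(1+2z)^{-1/2}$, and $\mu_*$ has density $(2\pi x)^{-1/2}e^{-x/2}$. An integration by parts gives $\ip{(x-1)\log x}{\mu_*}=2$. By uniform integrability,
$$\ip{(x-1)\log x}\mu\to2\qquad\text{as }\lambda\uparrow2.$$

For these kernels, \eqref{stat} gives
$$\frac{A+B}A=\frac32\Big(\frac{\nu_\alpha}{\nu_{\alpha-1}}+\frac{\nu_\beta}{\nu_{\beta-1}}\Big).$$
Taylor's formula shows that, uniformly on $\mathcal P$,
$$\frac{\nu_\alpha}{\nu_{\alpha-1}}=1-(1-\alpha)\ip{(x-1)\log x}\mu+O\big((1-\alpha)^2\big),$$
and similarly for $\beta$. Since $(1-\alpha)+(1-\beta)=2-\lambda$, we obtain $B/A=2-3(2-\lambda)+o(2-\lambda)$. Therefore
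$$\tau=3-\frac AB=\frac52-\frac34(2-\lambda)+o(2-\lambda),$$
which completes the proof of Theorem \ref{selfsim}. \qed

\section{Concluding remarks and open problems}\label{sec:end}

Theorems \ref{main}--\ref{holder} hold for the whole range $1<\lambda\le2$, whereas Theorem \ref{selfsim} is restricted to a neighborhood of the multiplicative kernel. That restriction is what makes the set $\mathcal P$ invariant. It would be interesting to construct profiles for all the kernels \eqref{ab}, and to decide whether $\tau<(\lambda+3)/2$ holds for all of them with $\lambda<2$.

We have not shown that the profile is unique, or that solutions of finite mass converge to it. Convergence would be expected to determine the true exponent of the gel mass at $t_c$, for which Theorem \ref{holder} gives only a small lower bound.

Finally, positivity of $K$ on the diagonal is used only in \eqref{band}. For kernels that vanish there, clusters of equal size do not interact, and we do not know whether the two critical times must still agree.

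\begin{thebibliography}{99}
\bibitem{Aldous98} D. Aldous, Emergence of the giant component in special Marcus--Lushnikov processes, Random Structures Algorithms 12 (1998).
\bibitem{Aldous99} D. Aldous, Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists, Bernoulli 5 (1999).
\bibitem{AGLS} G. Amir, O. Gurel-Gurevich, E. Lubetzky and A. Singer, Giant components in biased graph processes, arXiv preprint (2005).
\bibitem{AIM} L. Andreis, T. Iyer and E. Magnanini, Gelation in cluster coagulation processes, arXiv preprint (2023).
\bibitem{BLL} J. Banasiak, W. Lamb and Ph. Lauren\c{c}ot, Analytic Methods for Coagulation-Fragmentation Models, CRC Press (2019).
\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984).
\bibitem{BNV} M. Bonacini, B. Niethammer and J. J. L. Vel\'azquez, Self-similar gelling solutions for the coagulation equation with diagonal kernel, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).
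\bibitem{BF} G. Breschi and M. A. Fontelos, Selfsimilar solutions of the second kind representing gelation in finite time for the Smoluchowski equation, Nonlinearity 27 (2014).
\bibitem{DiB} E. DiBenedetto, Degenerate Parabolic Equations, Springer (1993).
\bibitem{vDE} P. G. J. van Dongen and M. H. Ernst, Scaling solutions of Smoluchowski's coagulation equation, J. Stat. Phys. 50 (1988).
\bibitem{EMP} M. Escobedo, S. Mischler and B. Perthame, Gelation in coagulation and fragmentation models, Comm. Math. Phys. 231 (2002).
\bibitem{EMR} M. Escobedo, S. Mischler and M. Rodriguez Ricard, On self-similarity and stationary problem for fragmentation and coagulation models, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{Fournier} N. Fournier, On gelation for the Smoluchowski coagulation equation, arXiv preprint (2025).
\bibitem{FL05} N. Fournier and Ph. Lauren\c{c}ot, Existence of self-similar solutions to Smoluchowski's coagulation equation, Comm. Math. Phys. 256 (2005).
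\bibitem{FL06} N. Fournier and Ph. Lauren\c{c}ot, Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels, J. Funct. Anal. 233 (2006).
\bibitem{HEZ} E. M. Hendriks, M. H. Ernst and R. M. Ziff, Coagulation equations with gelation, J. Stat. Phys. 31 (1983).
\bibitem{HP} D. Heydecker and R. I. A. Patterson, Bilinear coagulation equations, arXiv preprint (2019).
\bibitem{Jeon} I. Jeon, Existence of gelling solutions for coagulation-fragmentation equations, Comm. Math. Phys. 194 (1998).
\bibitem{Lee} M. H. Lee, A survey of numerical solutions to the coagulation equation, J. Phys. A 34 (2001).
\bibitem{MP} G. Menon and R. L. Pego, Approach to self-similarity in Smoluchowski's coagulation equations, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Norris} J. R. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, Ann. Appl. Probab. 9 (1999).
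\bibitem{Rez} F. Rezakhanlou, Gelation for Marcus--Lushnikov process, Ann. Probab. 41 (2013).
\bibitem{RW12} O. Riordan and L. Warnke, Achlioptas process phase transitions are continuous, Ann. Appl. Probab. 22 (2012).
\bibitem{RW15} O. Riordan and L. Warnke, The evolution of subcritical Achlioptas processes, Random Structures Algorithms 47 (2015).
\bibitem{SW} J. Spencer and N. Wormald, Birth control for giants, Combinatorica 27 (2007).
\end{thebibliography}

\end{document}
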